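\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Cdim}{\mathrm{Confdim}}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}
\title[Coarse K\"ahler rigidity]{Harmonic maps and coarse K\"ahler rigidity in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A classical application of harmonic maps, due to Sampson and Carlson--Toledo, is that a closed hyperbolic manifold of dimension at least three is not homotopy equivalent to a closed K\"ahler manifold. We show that this rigidity does not need a compact quotient. The boundary of a K\"ahler pinched Hadamard manifold of complex dimension $n\geq2$ has conformal dimension at least $2n$, so the manifold is not quasi-isometric to real hyperbolic space. This follows from an extension of Gromov's $L^2$ vanishing theorem: on a K\"ahler hyperbolic manifold of bounded geometry, the $L^p$ cohomology in degree $k<n$ vanishes for $1<p<2n/k$. We also prove the Siu--Sampson theorem for harmonic maps with derivative in $L^4$, on any complete K\"ahler manifold. As a consequence, the boundary of a non-elementary hyperbolic K\"ahler group has conformal dimension either $1$ or at least $4$. Complex hyperbolic spaces show that all these bounds are sharp.
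\end{abstract}

\section{Introduction}
The Schoen conjecture, that every quasi-isometry of $\mathbb H^2$ lies at a bounded distance from a harmonic map, was posed in a survey on harmonic maps in rigidity theory \cite{schoen}. Markovi\'c \cite{markovic} proved it. Benoist--Hulin \cite{bh} extended it to pinched Hadamard manifolds, that is, complete simply connected manifolds whose sectional curvature lies in a compact subset of $(-\infty,0)$. To\v{s}i\'c \cite{tosic} then replaced quasi-isometries by the larger class of non-collapsing maps.

A rigidity proof by harmonic maps has two halves, an existence theorem and a vanishing theorem. The results above supply the first half when no group is acting. Here we study the second half, in the K\"ahler setting. On a closed K\"ahler manifold, one integrates the Bochner formula of Siu \cite{siu} and Sampson \cite{sampson} to see that harmonic maps to hyperbolic manifolds have rank at most two. Hence cocompact lattices of $\mathbb H^m$, $m\geq3$, are not K\"ahler groups \cite{ct}. On a pinched Hadamard manifold this integration fails, since the boundary terms are as large as the integral. Our first result says that the rigidity survives.

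We write $\Cdim(\partial_\infty X)$ for the Ahlfors regular conformal dimension of the boundary of a Gromov hyperbolic space $X$. It is the infimum of all $Q$ such that some Ahlfors $Q$-regular metric on $\partial_\infty X$ is quasisymmetric to a visual metric. It is a quasi-isometry invariant, equal to $2n-1$ for $\mathbb H^{2n}$ and to $2n$ for the complex hyperbolic space $\mathbb{CH}^n$ \cite{pansu-conf}.

\begin{theorem}\label{thm:hadamard}
Let $X$ be a K\"ahler pinched Hadamard manifold of complex dimension $n\geq2$. Then
\begin{enumerate}
\item $\Cdim(\partial_\infty X)\geq 2n$,
\item $X$ has no coarse embedding into $\mathbb H^{2n}$, and in particular is not quasi-isometric to it,
\item if the sectional curvature of $X$ is at most $-1$, then
\[\limsup_{R\to\infty}\frac1R\log\vol\, B_R(x)\geq2n.\]
\end{enumerate}
\end{theorem}

Our second result is a vanishing theorem for harmonic maps of infinite energy. It makes no assumption on the curvature of the domain.

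\begin{definition}
A Riemannian manifold $Y$ has non-positive Hermitian sectional curvature if the complex multilinear extension of its curvature tensor satisfies $R(Z,Z',\bar Z,\bar Z')\leq0$ for all $Z,Z'\in T_yY\otimes\mathbb C$ and $y\in Y$.
\end{definition}

Euclidean spaces and symmetric spaces of non-compact type are examples.

\begin{theorem}\label{thm:harmonic}
Let $X$ be a complete K\"ahler manifold, and let $Y$ have non-positive Hermitian sectional curvature. Any harmonic map $h:X\to Y$ with $\int_X|dh|^4<\infty$ is pluriharmonic. If $X$ has infinite volume, then $dh$ has rank at most two everywhere.
\end{theorem}

With $\int_X|dh|^2<\infty$ in place of the hypothesis, pluriharmonicity is classical; see \cite{gromov-group,li,abr} for functions. Theorem \ref{thm:harmonic} gives a new restriction on K\"ahler groups, meaning fundamental groups of closed K\"ahler manifolds. We say that a group is of surface type if its quotient by some finite normal subgroup is a cocompact Fuchsian group. The boundary of such a group has conformal dimension $1$.

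\begin{theorem}\label{thm:hyperbolic-groups}
Let $\Gamma$ be a non-elementary hyperbolic K\"ahler group. Then either $\Gamma$ is of surface type, or $\Cdim(\partial_\infty\Gamma)\geq4$. If $\Gamma$ is the fundamental group of a closed aspherical K\"ahler manifold of complex dimension $n\geq2$, then $\Cdim(\partial_\infty\Gamma)\geq2n$.
\end{theorem}

\subsection{More precise results}
Theorems \ref{thm:hadamard} and \ref{thm:hyperbolic-groups} come from statements about $L^p$ cohomology. For $1<p<\infty$, let $L^pH^k(X)$ be the space of closed $k$-forms in $L^p$, modulo those with a primitive in $L^p$. We do not take the closure of the exact forms.

\begin{definition}
A complete K\"ahler manifold $(X,\omega)$ is K\"ahler hyperbolic if $\omega=d\theta$ for a smooth bounded real $1$-form $\theta$. It has bounded geometry if its injectivity radius is positive, and the curvature tensor and each of its covariant derivatives are bounded.
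\end{definition}

Gromov \cite{gromov} showed that a K\"ahler hyperbolic manifold has no $L^2$ cohomology outside the middle degree. The main result of this paper determines how far the exponent can be moved.

\begin{theorem}\label{thm:vanishing}
Let $X$ be a K\"ahler hyperbolic manifold of bounded geometry and complex dimension $n$. Let $1<p<\infty$, and suppose that
\begin{equation}\label{eq:range}
k<n\text{ and }kp<2n,\qquad\text{or}\qquad k>n\text{ and }kp>2n.
\end{equation}
Then $L^pH^k(X)=0$. Moreover, every $\db$-closed $k$-form in $L^p$ equals $\db\beta$ for some $\beta\in L^p$.
\end{theorem}

Gromov \cite{gromov-group} also showed that a K\"ahler group with non-zero first $\ell^2$-Betti number is of surface type (see \cite{abr} for a full account). Here the exponent can be doubled.

\begin{theorem}\label{thm:groups}
Let $X$ be the universal cover of a closed K\"ahler manifold with non-amenable fundamental group $\Gamma$. If $L^pH^1(X)\neq0$ for some $1<p\leq4$, then $\Gamma$ is of surface type.
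\end{theorem}

\begin{remark}
\begin{enumerate}
\item The space $L^pH^1(X)$ in Theorem \ref{thm:groups} is the first $\ell^p$ cohomology of $\Gamma$. The hypothesis therefore depends only on the quasi-isometry class of $\Gamma$.
\item Pansu \cite{pansu-pinching} proved vanishing theorems for the $L^p$ cohomology of pinched Hadamard manifolds, in ranges that depend on the pinching constants. The range (\ref{eq:range}) depends neither on the curvature bounds nor on $\norm{\theta}_\infty$.
\item We do not treat the endpoint $kp=2n$ in Theorem \ref{thm:vanishing}, nor the cases of equality in Theorems \ref{thm:hadamard} and \ref{thm:hyperbolic-groups}.
\end{enumerate}
\end{remark}

\subsection{The exponents are sharp}
The space $\mathbb{CH}^n$, with curvature in $[-4,-1]$, gives equality in Theorem \ref{thm:hadamard}(1) and (3). Its cocompact lattices show that both bounds in Theorem \ref{thm:hyperbolic-groups} are attained. By work of Pansu and Bourdon--R\'emy \cite[Theorem 6.1]{br}, we have $L^pH^k(\mathbb{CH}^n)\neq0$ when $0<k<n$ and $p$ is slightly larger than $2n/k$, and when $n<k<2n$ and $p$ is slightly smaller than $2n/k$. So the thresholds in Theorems \ref{thm:vanishing} and \ref{thm:groups} cannot be improved.

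For Theorem \ref{thm:harmonic}, view $\mathbb{CH}^2$ as the unit ball and fix $p>4$. Let $u_0$ be a smooth function on the closed ball that vanishes on a non-empty open subset $O$ of the sphere, but not on the whole sphere. Then $du_0\in L^p(\mathbb{CH}^2)$. Lemma \ref{lm:representative} below gives a harmonic function $u$ with $du\in L^p$, such that $u-u_0$ is Lipschitz and in $L^p$. Thus $u$ and $u_0$ have the same boundary values. If $u$ were pluriharmonic, it would vanish on every complex affine disc with boundary in $O$, and hence everywhere. So $u$ is not pluriharmonic.

\subsection{Organization and a brief outline}
In \S\ref{sec:prelim} we recall standard facts about manifolds of bounded geometry.

In \S\ref{sec:harmonic} we prove Theorems \ref{thm:harmonic} and \ref{thm:groups}. The usual proof of pluriharmonicity tests the Siu--Sampson formula against a cutoff function. We test it against the resolvent of the Laplacian applied to the energy density. The Hodge index theorem then gives every term a sign.

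In \S\ref{sec:weights} we prove Theorem \ref{thm:weights}, which is the main new ingredient. It says that for $q>n$, every $\ell^q$ function on a net in $X$ lies below an $\ell^q$ weight $e^{-v}$ that is almost plurisuperharmonic. The exponent $n$ comes from the homogeneity of the Monge--Amp\`ere operator.

In \S\ref{sec:vanishing} we prove Theorem \ref{thm:vanishing}. For $k<n$, we solve the $\db$-equation in $L^2(e^{-av})$ for all $a<n-k$. The weights are plentiful enough to recover $L^p$ estimates from these, and the two conditions $q>n$ and $a<n-k$ combine to give $kp<2n$.

In \S\ref{sec:boundary} we deduce Theorems \ref{thm:hadamard} and \ref{thm:hyperbolic-groups}.

\subsection*{Notation}
All manifolds are connected, and $n$ is the complex dimension of $X$. We write $A\lesssim B$ if $A\leq CB$, where $C$ depends only on $X$ and on the numerical parameters fixed at that point. Further,
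\begin{itemize}
\item[--] $B_R(x)$ is the open metric ball in $X$, and $\mathbb B_R$ is the ball of radius $R$ about $0\in\mathbb C^n$, with K\"ahler form $\omega_e=\ddb|y|^2$,
\item[--] for a $(1,0)$-form $\xi$ we put $[\xi]=i\xi\wedge\bar\xi$, so that $[\xi]\leq\omega$ if and only if $|\xi|\leq1$,
\item[--] $\Delta=dd^*+d^*d$ is the non-negative Laplacian,
\item[--] psh means plurisubharmonic, and $u$ is $\varepsilon\omega$-psh if its sum with any local potential of $\varepsilon\omega$ is psh,
\item[--] $L^2(w)$ is the space of forms $\alpha$ with $\int_X|\alpha|^2w<\infty$.
\end{itemize}

\section{Preliminaries on bounded geometry}\label{sec:prelim}
In this section $X$ is a complete K\"ahler manifold of bounded geometry.

\subsection{Charts and nets}\label{subsec:charts}
There are a constant $K\geq1$ and holomorphic charts $\Phi_x:\mathbb B_1\to X$, for $x\in X$, such that
\[\Phi_x(0)=x\quad\text{and}\quad K^{-1}\omega_e\leq\Phi_x^*\omega\leq K\omega_e,\]
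and such that each derivative of $\Phi_x^*\omega$ is bounded independently of $x$ (see \cite[Theorem 9]{wy}). We fix $r_0>0$ with $B_{r_0}(x)\subset\Phi_x(\mathbb B_{1/4})$ for all $x$, and a maximal $r_0$-separated set $\Lambda\subset X$. The sets $U_z=\Phi_z(\mathbb B_1)$, for $z\in\Lambda$, cover $X$ with multiplicity at most some $N$. We fix a smooth function $\zeta:\mathbb B_1\to[0,1]$ that equals $1$ on $\mathbb B_{1/4}$ and has compact support in $\mathbb B_{1/2}$, and put $\zeta_z=\zeta\circ\Phi_z^{-1}$.

Choose a Borel partition $(V_z)_{z\in\Lambda}$ of $X$ with $V_z\subset B_{r_0}(z)$. For a form $\alpha$ put
\[|\alpha|_z=\norm{\alpha}_{L^2(V_z)}\quad\text{and}\quad\norm{\alpha}_{(p)}=\Big(\sum_{z\in\Lambda}|\alpha|_z^p\Big)^{1/p}.\]
Let $\mathcal L^p$ be the space of forms with $\norm\alpha_{(p)}<\infty$. Its dual is $\mathcal L^{p'}$, where $p'=p/(p-1)$. Let $\mathcal S^p$ be the space of smooth forms that lie in $L^p$ together with all their covariant derivatives. By the local Sobolev inequality, forms in $\mathcal S^p$ are bounded and lie in $\mathcal L^p$. We will also use that a Lipschitz function in $L^p$ tends to zero at infinity.

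\subsection{Smoothing by the heat operator}
\begin{lemma}\label{lm:heat}
Let $1<p<\infty$, and let $D$ be $d$ or $\db$. The operator $e^{-\Delta}$ maps $L^p$ and $\mathcal L^p$ to $\mathcal S^p$, and commutes with $D$. If $\alpha\in L^p$ and $D\alpha=0$, then $\alpha-e^{-\Delta}\alpha=D\beta$ for some $\beta\in L^p$. If $\alpha\in\mathcal S^p$, we can take $\beta\in\mathcal S^p$.
\end{lemma}
\begin{proof}
This is standard. For times $\tau\leq1$, the heat kernel on forms and its derivatives satisfy uniform Gaussian bounds \cite{cgt}. These give the mapping properties, and show that $D^*e^{-\tau\Delta}$ has norm $\lesssim\tau^{-1/2}$ on $L^p$. Since $X$ is K\"ahler, $\Delta$ is a constant multiple of $DD^*+D^*D$. We take for $\beta$ the same multiple of $\int_0^1D^*e^{-\tau\Delta}\alpha\,d\tau$. If $\alpha\in\mathcal S^p$, then $\Delta^j\beta\in L^p$ for all $j$, and so $\beta\in\mathcal S^p$ by elliptic regularity.
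\end{proof}

We say that $X$ has a spectral gap if $0$ is not in the $L^2$ spectrum of $\Delta$ on functions.

\begin{lemma}\label{lm:representative}
Suppose that $X$ has a spectral gap, and let $u_0$ be a function with $du_0\in L^p$, where $1<p<\infty$. Then there is a harmonic function $u$ with $u-u_0\in L^p$ and $du\in\mathcal S^p$.
\end{lemma}
\begin{proof}
By Lemma \ref{lm:heat} we may assume that $du_0\in\mathcal S^p$. On functions, $e^{-\tau\Delta}$ decays exponentially in $L^2$ and contracts $L^1$ and $L^\infty$. By interpolation it decays exponentially in $L^p$. Thus $u_1=\int_0^\infty e^{-\tau\Delta}\Delta u_0\,d\tau$ lies in $L^p$ and solves $\Delta u_1=\Delta u_0$. By elliptic regularity $u_1\in\mathcal S^p$, and we set $u=u_0-u_1$.
\end{proof}

\section{Harmonic maps with derivative in $L^4$}\label{sec:harmonic}
Both Theorem \ref{thm:harmonic} and Theorem \ref{thm:groups} follow from the next lemma. On compact surfaces, the Hodge index theorem was applied to forms that are not closed by Buchdahl \cite{buchdahl} and Lamari \cite{lamari}. The lemma is a non-compact relative of their arguments.

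\begin{lemma}\label{lm:index}
Let $X$ be a complete K\"ahler manifold with $n\geq2$. Let $T\geq0$ be a smooth $(1,1)$-form in $L^2$, such that
\[\ddb T\wedge\omega^{n-2}=Q\,\omega^n\quad\text{with }Q\geq0.\]
Then $Q=0$. If $X$ has infinite volume, then $T$ has rank at most one everywhere. If $X$ has a spectral gap and $T\not\equiv0$, then $T=-\ddb\psi$ for a smooth positive function $\psi\in L^2$.
\end{lemma}

We first derive the two theorems, and then prove the lemma in \S\ref{subsec:index}. Both theorems are trivial for $n=1$, so we assume $n\geq2$.

\begin{proof}[Proof of Theorem \ref{thm:harmonic}]
In holomorphic coordinates put $h_j=dh(\partial/\partial y_j)\in TY\otimes\mathbb C$, and define
\[T=i\sum_{j,l}\langle h_j,\overline{h_l}\rangle\,dy_j\wedge d\bar y_l,\]
where the metric of $Y$ is extended bilinearly. Then $T\geq0$ and $T\in L^2$. For harmonic $h$, the Siu--Sampson formula \cite{siu,sampson} states that $\ddb T\wedge\omega^{n-2}=Q\,\omega^n$, where in a unitary frame
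\[Q=c_n|\nabla^{0,1}\partial h|^2-c_n'\sum_{j,l}R(h_j,h_l,\overline{h_j},\overline{h_l})\]
with $c_n,c_n'>0$. Both terms are non-negative, so Lemma \ref{lm:index} gives $\nabla^{0,1}\partial h=0$. This says that $h$ is pluriharmonic. If $X$ has infinite volume, the $h_j$ span a complex space of dimension at most one. Hence $dh$ has real rank at most two.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:groups}]
The manifold $X$ has bounded geometry, and it has a spectral gap since $\Gamma$ is non-amenable \cite{brooks}. As $X$ is simply connected, Lemma \ref{lm:representative} turns a non-zero class in $L^pH^1(X)$ into a non-constant real harmonic function $u$ with $du\in\mathcal S^p\subset L^4$. By Theorem \ref{thm:harmonic}, $u$ is the real part of a holomorphic function $F$.

We apply Lemma \ref{lm:index} to the closed form $T=\ddb|F|^2$. We get a positive $\psi\in L^2$ such that $\psi+|F|^2$ is pluriharmonic. Since $\Delta\psi$ is bounded, local elliptic estimates show that $\psi$ is Lipschitz. Therefore $\psi$ tends to zero at infinity.

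Let $Z$ be a connected component of a fibre of $F$. Then $\psi|_Z$ attains its maximum, and it is the restriction of a pluriharmonic function. By the maximum principle on analytic sets, $\psi|_Z$ is a positive constant. It follows that $Z$ is compact.

Since all components of all fibres of $F$ are compact, $F$ has a Stein factorization $X\to S\to\mathbb C$ \cite{cartan}. Here $S$ is a non-compact Riemann surface, and $X\to S$ is a proper holomorphic surjection with connected fibres. In particular $S$ is simply connected. The function $F$ is constant on every compact connected analytic subset of $X$, so the fibres of $X\to S$ are exactly the maximal such subsets. Hence $\Gamma$ permutes them, and acts on $S$ by biholomorphisms. This action is proper and cocompact because $X\to S$ is proper and onto. As $\Gamma$ is non-amenable, $S$ is not $\mathbb C$. So $S$ is the disc, and $\Gamma$ is of surface type.
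\end{proof}

\subsection{Proof of Lemma \ref{lm:index}}\label{subsec:index}
Here we integrate against $\omega^n$. For real $(1,1)$-forms $S,S'$, define the function $B(S,S')$ by
\[S\wedge S'\wedge\omega^{n-2}=B(S,S')\,\omega^n,\]
and let $S_0=S-B(S,\omega)\omega$ be the primitive part of $S$. The form $-B$ is positive definite on primitive forms, and we use it as their norm. Thus $B(S,S)=B(S,\omega)^2-|S_0|^2$.

Put $f=B(T,\omega)\geq0$ and $L\varphi=B(\ddb\varphi,\omega)$, so that $L$ is a negative multiple of $\Delta$. We may assume that $f\not\equiv0$. Since $T\geq0$, we have $B(T,T)\geq0$, with equality exactly where $T$ has rank at most one.

Let $\varphi$ be a smooth real function with compact support, and set $S=T+\ddb\varphi$. By Stokes' theorem, $\int B(S,S)=\int B(T,T)+2\int\varphi Q$. In other words,
\begin{equation}\label{eq:index-identity}
\int B(T,T)+2\int\varphi Q+\int|(T+\ddb\varphi)_0|^2=\int(f+L\varphi)^2.
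\end{equation}
For $t>0$, let $\psi_t=(t-L)^{-1}f\in L^2$. This function is smooth and positive, and it increases as $t$ decreases.

\begin{claim}
There are smooth compactly supported functions $\varphi_j\geq0$ with $(t-L)\varphi_j\to f$ in $L^2$.
\end{claim}
\begin{proof}
Otherwise the Hahn--Banach theorem gives $u\in L^2$ with $\int uf<0$ and $(t-L)u\geq0$ as a distribution. But on a complete Riemannian manifold, every $u\in L^2$ with $(t-L)u\geq0$ is non-negative. This is the positivity preserving property, proved by Pigola--Valtorta--Veronelli \cite{pvv}. It contradicts $f\geq0$.
\end{proof}

The resolvent is bounded, so $\varphi_j\to\psi_t$ and $f+L\varphi_j\to t\psi_t$ in $L^2$. We pass to the limit in (\ref{eq:index-identity}), using Fatou's lemma and weak lower semicontinuity of the $L^2$ norm. This gives
\begin{equation}\label{eq:index-inequality}
\int B(T,T)+2\int\psi_tQ+\int|(T+\ddb\psi_t)_0|^2\leq\int(t\psi_t)^2.
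\end{equation}
As $t\to0$, the spectral theorem shows that $t\psi_t$ converges in $L^2$ to the projection of $f$ to $\ker L$. By completeness, this kernel consists of the constants that lie in $L^2$.

If $X$ has finite volume, the limit is a positive constant. Multiplying (\ref{eq:index-inequality}) by $t$ and applying Fatou's lemma, we get $Q=0$.

If $X$ has infinite volume, the right-hand side of (\ref{eq:index-inequality}) tends to zero. Since $\psi_t\geq\psi_1>0$ for $t\leq1$, we get $Q=0$ and $B(T,T)=0$.

Finally, if $X$ has a spectral gap, then $\psi_t$ converges in $L^2$ to the smooth positive function $\psi=(-L)^{-1}f$. The form $T+\ddb\psi$ is primitive by the definition of $\psi$, and its primitive part vanishes by (\ref{eq:index-inequality}). Hence $T=-\ddb\psi$. \qed

\section{Almost plurisuperharmonic weights}\label{sec:weights}
In this section $X$ is any complete K\"ahler manifold of bounded geometry. We use the notation of \S\ref{subsec:charts}.

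\begin{thm}\label{thm:weights}
For any $q>n$ and $0<t<1$, there is a constant $C$ with the following property. For any non-negative $g\in\ell^q(\Lambda)$ that is not identically zero, there is a smooth function $v:X\to\mathbb R$ such that
\begin{gather}
\ddb v+t\omega\geq(1-t)[\partial v],\label{eq:w1}\\
|dv|\leq C\quad\text{and}\quad\ddb v\leq C\omega,\label{eq:w2}\\
g\leq e^{-v}\text{ on }\Lambda\quad\text{and}\quad\sum_{z\in\Lambda}e^{-qv(z)}\leq C\sum_{z\in\Lambda}g(z)^q.\label{eq:w3}
\end{gather}
\end{thm}

For $t=0$, condition (\ref{eq:w1}) would say that $-e^{-v}$ is psh. The proof has two steps. We first build a rough weight out of psh envelopes, and then smooth it.

For $0<c\leq\frac14$, let $\mathcal W_c$ be the set of bounded measurable functions $W\geq0$ on $X$ that satisfy
\begin{equation}\label{eq:class}
\ddb W\leq cW\omega_e
\end{equation}
as currents, in every chart $\Phi_x$. Inequality (\ref{eq:class}) is linear and has constant coefficients, so it is preserved by mollification and by $L^1_{\mathrm{loc}}$ limits. It is also preserved by taking the minimum of two functions. Indeed, after mollifying and adding small constants, we may take $W_1,W_2$ smooth and positive. The expression $(W_1^{-m}+W_2^{-m})^{-1/m}$ is concave, increasing and homogeneous of degree one in $(W_1,W_2)$, so it satisfies (\ref{eq:class}). We then let $m\to\infty$.

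\begin{lemma}\label{lm:rough}
Let $q>n$ and $0<c\leq\frac14$. For any non-negative $g\in\ell^q(\Lambda)$, there is $W\in\mathcal W_c$ such that $W\geq g(z)$ on $B_{r_0}(z)$ for all $z\in\Lambda$, and
\[\int_XW^q\lesssim\sum_{z\in\Lambda}g(z)^q.\]
\end{lemma}

\begin{lemma}\label{lm:smooth}
For any $0<t<1$, there are $0<c\leq\frac14$, $0<r\leq r_0/2$ and $C>0$ with the following property. For any non-zero $W\in\mathcal W_c$, there is a smooth function $v$ that satisfies (\ref{eq:w1}), (\ref{eq:w2}) and
\[\Big|v(x)+\log\essinf_{B_r(x)}W\Big|\leq C\quad\text{for all }x\in X.\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:weights}]
Take $c,r,C$ from Lemma \ref{lm:smooth}. Let $W$ be given by Lemma \ref{lm:rough}, and let $v$ be its smoothing. After subtracting $C$ from $v$, we have for $z\in\Lambda$
\[g(z)^q\leq e^{-qv(z)}\lesssim\essinf_{B_r(z)}W^q\lesssim\int_{B_r(z)}W^q.\]
The balls $B_r(z)$ are disjoint, so (\ref{eq:w3}) follows.
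\end{proof}

\subsection{Envelopes: Proof of Lemma \ref{lm:rough}}
The argument is a complex version of the Alexandrov--Bakelman--Pucci estimate, applied at every height. A related bound for the $L^n$ norm of a psh function by its Monge--Amp\`ere mass is due to B\l ocki \cite{blocki}. We use two local facts about the Bedford--Taylor operator on bounded psh functions.
\begin{enumerate}
\item[(a)] The Monge--Amp\`ere measure of the upper envelope below a continuous obstacle vanishes on the open set where the envelope is strictly below the obstacle \cite[\S9]{bt}.
\item[(b)] If $u\leq u'$ are bounded and psh, then $\mathbf 1_{\{u=u'\}}(\ddb u)^n\leq(\ddb u')^n$. This is Demailly's inequality for $\max(u,u')$; see \cite[Chapter 3]{gz}.
\end{enumerate}
By adding local potentials, both facts apply to $A\omega$-psh functions for any constant $A>0$.

For $\delta\in2^{\mathbb Z}$, consider the finite set $E_\delta=\{z\in\Lambda:g(z)>\delta\}$. Put
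\[G=\sum_{z\in E_\delta}g(z)\zeta_z\quad\text{and}\quad\varepsilon=c\delta/K.\]
Let $u_\delta$ be the supremum of all $\varepsilon\omega$-psh functions on $X$ that are at most $-G$.

\begin{claim}\label{claim:abp}
The function $u_\delta$ is bounded and $\varepsilon\omega$-psh, and
\[\vol\{u_\delta<0\}\lesssim\delta^{-n}\sum_{z\in E_\delta}g(z)^n.\]
\end{claim}
\begin{proof}
By bounded geometry, $X$ has a smooth proper function $\rho\geq0$ with bounded gradient and Hessian. Let $\chi:\mathbb R\to[0,1]$ be smooth, compactly supported and equal to $1$ near $0$. For large $R$, the function $-\norm G_\infty\chi(\rho/R)$ is $\varepsilon\omega$-psh and at most $-G$. Hence $u_\delta$ is bounded and has compact support. Its upper semicontinuous regularization is again a competitor, so $u_\delta$ is $\varepsilon\omega$-psh.

Let $\mu=(\varepsilon\omega+\ddb u_\delta)^n$, and let $Z$ be the support of $G$. By (a), $\mu$ is carried by the contact set $\{u_\delta=-G\}$. By (b), we therefore have
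\begin{equation}\label{eq:off-support}
\mu\leq\mathbf 1_{\{u_\delta=0\}}\varepsilon^n\omega^n\quad\text{on }X\setminus Z.
\end{equation}
Now let $x\in Z$, and let $g_x$ be the sum of $g(z)$ over those $z\in E_\delta$ for which $x\in\operatorname{supp}\zeta_z$. Note that $\varepsilon\leq\delta<g_x$. Near $x$, both $u_\delta$ and $-G$ are $A\omega$-psh, for a constant $A$ with $\varepsilon\leq A\lesssim g_x$. By (a) and (b), near $x$ we have
\[\mu\leq\mathbf 1_{\{u_\delta=-G\}}(A\omega+\ddb u_\delta)^n\leq(A\omega-\ddb G)^n\lesssim\sum_{z\in E_\delta}g(z)^n\mathbf 1_{U_z}\,\omega^n.\]
Thus $\mu(Z)\lesssim\sum_{z\in E_\delta}g(z)^n$.

Since $u_\delta$ has compact support, Stokes' theorem gives $\int_X(\mu-\varepsilon^n\omega^n)=0$. Combining this with (\ref{eq:off-support}), we get
\[\varepsilon^n\int_{Z\cup\{u_\delta<0\}}\omega^n\leq\mu(Z),\]
and the claim follows.
\end{proof}

In any chart, $\ddb(\delta-u_\delta)\leq\varepsilon\omega\leq c\delta\omega_e\leq c(\delta-u_\delta)\omega_e$. So $\delta-u_\delta\in\mathcal W_c$, and hence
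\[W=\inf_{\delta\in2^{\mathbb Z}}(\delta-u_\delta)\]
also belongs to $\mathcal W_c$. On $B_{r_0}(z)$ we have $\delta-u_\delta\geq g(z)$ for every $\delta$: either $\delta\geq g(z)$, or $z\in E_\delta$ and $-u_\delta\geq g(z)$ there. Thus $W\geq g(z)$ on $B_{r_0}(z)$. Finally $\{W>\delta\}\subset\{u_\delta<0\}$, so Claim \ref{claim:abp} and $q>n$ give
\[\int_XW^q\lesssim\sum_\delta\delta^q\,\vol\{W>\delta\}\lesssim\sum_{z\in\Lambda}g(z)^n\sum_{\delta<g(z)}\delta^{q-n}\lesssim\sum_{z\in\Lambda}g(z)^q.\]
This proves Lemma \ref{lm:rough}. \qed

\subsection{Deforming to smooth weights: Proof of Lemma \ref{lm:smooth}}
We mollify $\varphi=-\log W$ in charts and glue the results. The method is that of Demailly \cite{demailly-reg} and B\l ocki--Ko\l odziej \cite{bk}. What we need in addition is to keep the gradient term in (\ref{eq:w1}), and to have constants independent of $W$. We will choose $c$ and a large number $m$ first, and $r$ last.

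Suppose for the moment that $W$ is smooth and positive. In a chart, (\ref{eq:class}) reads
\begin{equation}\label{eq:log-class}
\ddb\varphi\geq[\partial\varphi]-c\,\omega_e.
\end{equation}
Since $c\leq\frac14$, the function $\tilde\varphi=\varphi/2+c|y|^2$ satisfies
\[\ddb\tilde\varphi\geq\tfrac12[\partial\varphi]+\tfrac c2\omega_e\geq\tfrac12[\partial\varphi]+2c^2\omega_e\geq[\partial\tilde\varphi]\]
on $\mathbb B_1$. This says that $-e^{-\tilde\varphi}=-W^{1/2}e^{-c|y|^2}$ is psh.

By approximation, $-W^{1/2}e^{-c|y|^2}$ agrees almost everywhere with a psh function for every $W\in\mathcal W_c$. By the maximum principle and connectedness of $X$, a non-zero $W\in\mathcal W_c$ is locally bounded below by positive constants. Approximating again, we see that $\varphi+c|y|^2$ agrees almost everywhere with a psh function. Moreover, every mollification of $\varphi$ satisfies (\ref{eq:log-class}), by Jensen's inequality.

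Put $M_\rho(x)=\esssup_{B_\rho(x)}\varphi$. Below, $o(1)$ denotes a quantity that tends to zero as $r\to0$, uniformly in $W$, the point and the chart.

\begin{claim}\label{claim:three-circles}
For any fixed $\lambda\geq1$, we have $M_{\lambda r}(x)-M_{r/\lambda}(x)=o(1)$.
\end{claim}
\begin{proof}
In the chart $\Phi_x$, let $I(\rho)$ be the essential infimum of $W^{1/2}e^{-c|y|^2}$ on $\mathbb B_\rho$. By the three circles theorem, $I$ is a concave function of $\log\rho\in(-\infty,0)$. It is also positive, so
\[1\leq\frac{I(\rho_1)}{I(\rho_2)}\leq\frac{\log\rho_1}{\log\rho_2}\quad\text{for }0<\rho_1<\rho_2<1.\]
The right-hand side tends to $1$ when $\rho_2\to0$ with $\rho_2/\rho_1$ fixed. The claim follows, since metric and Euclidean balls are uniformly comparable.
\end{proof}

For $z\in\Lambda$, let $v_z$ be the standard mollification of $\varphi$ at scale $r$ in the chart $\Phi_z$. It is defined on $\Phi_z(\mathbb B_{1/2})$ for small $r$.

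\begin{claim}\label{claim:mollify}
On $\Phi_z(\mathbb B_{1/2})$ we have $v_z=M_r+o(1)$. For small $r$, we also have $|dv_z|\lesssim r^{-1}$ and $|\nabla^2v_z|\lesssim r^{-2}$.
\end{claim}
\begin{proof}
Let $x=\Phi_z(y)$. Let $\hat\varphi$ be the psh representative of $\varphi+c|\cdot|^2$, and let $A$ be its supremum on $y+\mathbb B_{3r}$. By Claim \ref{claim:three-circles}, we have $A=M_r(x)+c|y|^2+o(1)$, and there is $y'\in y+\mathbb B_r$ with $A-\hat\varphi(y')=o(1)$. Note that
\[y+\mathbb B_r\subset y'+\mathbb B_{2r}\subset y+\mathbb B_{3r}.\]
By the sub-mean value inequality on the middle ball, the non-negative function $A-\hat\varphi$ has mean $o(1)$ on $y+\mathbb B_r$. Hence $|\varphi-M_r(x)|$ has mean $o(1)$ on $y+\mathbb B_r$. This gives all three estimates.
\end{proof}

Given $m\geq1$, we take $r$ so small that $|v_z-M_r|\leq\frac1{2m}$ for all $z$, and define
\[v=\frac1m\log\sum_{z\in\Lambda}\zeta_z^2e^{mv_z}.\]
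At each point, at most $N$ of the $\zeta_z$ are non-zero, and at least one equals $1$. So $v-M_r$ is uniformly bounded, and (\ref{eq:w2}) follows from Claim \ref{claim:mollify}.

It remains to check (\ref{eq:w1}) at a given point. If $\zeta_z$ vanishes there, then so does the $2$-jet of $\zeta_z^2$, and we may drop that term. For the remaining $z$, put
\[f_z=v_z+\tfrac2m\log\zeta_z\quad\text{and}\quad\pi_z=e^{m(f_z-v)}.\]
Then $\sum\pi_z=1$ and $\pi_z\leq e\,\zeta_z^2$. Differentiating, we get $\partial v=\sum\pi_z\partial f_z$ and
\[\ddb v=\sum\pi_z\,\ddb f_z+m\Big(\sum\pi_z[\partial f_z]-[\partial v]\Big).\]
The expression in parentheses is non-negative by convexity. Next, for a constant $A_0$ that depends only on $X$, we have
\begin{gather*}
\ddb f_z\geq[\partial v_z]-Kc\,\omega-\frac{A_0}{m\zeta_z^2}\,\omega,\\
[\partial f_z]\leq\Big(1+\frac1m\Big)[\partial v_z]+\frac{A_0}{m\zeta_z^2}\,\omega.
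\end{gather*}
The first line uses (\ref{eq:log-class}) for $v_z$, and the second uses the Cauchy--Schwarz inequality. Averaging against $\pi_z$, we obtain
\[\ddb v\geq\frac m{m+1}[\partial v]-\Big(Kc+\frac{2eNA_0}m\Big)\omega.\]
This implies (\ref{eq:w1}) once $c$ is small and $m$ is large, depending only on $t$ and $X$. \qed

\section{Vanishing of $L^p$ cohomology}\label{sec:vanishing}
In this section we prove Theorem \ref{thm:vanishing}. The manifold $X$ now has bounded geometry, and $\omega=d\theta$ with $\theta$ bounded. There are three steps.
\begin{enumerate}
\item We solve the $\db$-equation in $L^2(e^{-av})$, for the functions $v$ of Theorem \ref{thm:weights}.
\item We deduce that it is solvable in $\mathcal L^p$, by fitting the weight to the data. This is the extrapolation principle of Rubio de Francia \cite{rdf}, with Theorem \ref{thm:weights} in the role of the maximal inequality.
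\item We pass from $\db$ to $d$ one bidegree at a time.
\end{enumerate}

\subsection{The weighted estimate}
The proof below combines two known devices. One is Gromov's twisting by a connection whose curvature is a multiple of the K\"ahler form \cite{gromov}. The other is the change of weight by a function with self-bounded gradient, due to Donnelly--Fefferman \cite{df} and Berndtsson--Charpentier \cite{bc}.

\begin{proposition}\label{prop:weighted}
Let $a\in\mathbb R$ satisfy $(k-n)(a+k-n)>0$. Then there is $0<t<1$ with the following property. Suppose $v$ satisfies (\ref{eq:w1}) and (\ref{eq:w2}). Then every $\db$-closed $k$-form $\alpha\in L^2(e^{-av})$ equals $\db\beta$, with
\[\int_X|\beta|^2e^{-av}\lesssim\int_X|\alpha|^2e^{-av}.\]
The implicit constant depends on $v$ only through the constant in (\ref{eq:w2}).
\end{proposition}
\begin{proof}
Put $\omega'=2t\omega+\ddb v$. By (\ref{eq:w1}) and (\ref{eq:w2}),
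\begin{equation}\label{eq:new-metric}
t\omega+(1-t)[\partial v]\leq\omega'\leq(2+C)\omega.
\end{equation}
So $\omega'$ is a complete K\"ahler metric uniformly equivalent to $\omega$, and it suffices to prove the estimate for $\omega'$. In the rest of the proof, norms and adjoints refer to $\omega'$, except for $\norm\theta_\infty$. We have $\omega'=d\theta'$ for the real form
\[\theta'=2t\theta+\tfrac i2(\db v-\partial v).\]

Let $b$ be a real number with $b(k-n)>0$. The unitary connection $\nabla=d-ib\theta'$ on the trivial line bundle has curvature form $i\Theta=b\omega'$. Its $(0,1)$-part is
\[\nabla''=\db+\big(\tfrac b2\db v-2ibt\,\theta^{0,1}\big)\wedge\,.\]
By the Bochner--Kodaira--Nakano inequality \cite[Chapter VII]{demailly-book}, every smooth compactly supported $k$-form $\gamma$ satisfies
\begin{equation}\label{eq:nakano}
\norm{\nabla''\gamma}_2^2+\norm{(\nabla'')^*\gamma}_2^2\geq b(k-n)\norm\gamma_2^2.
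\end{equation}

Now consider the operator $D=e^{-av/2}\,\db\,e^{av/2}$. We have $D=\nabla''+\xi\wedge\,$, where
\[\xi=\tfrac{a-b}2\,\db v+2ibt\,\theta^{0,1}.\]
By (\ref{eq:new-metric}), we have $|\db v|\leq(1-t)^{-1/2}$ and $|\theta^{0,1}|\leq t^{-1/2}\norm\theta_\infty$. Moreover $|\xi\wedge\gamma|^2+|(\xi\wedge)^*\gamma|^2=|\xi|^2|\gamma|^2$ pointwise. So (\ref{eq:nakano}) and the triangle inequality give
\begin{equation}\label{eq:gap}
\big(\norm{D\gamma}_2^2+\norm{D^*\gamma}_2^2\big)^{1/2}\geq\kappa\norm\gamma_2,
\end{equation}
where
\[\kappa=\sqrt{b(k-n)}-\frac{|a-b|}{2\sqrt{1-t}}-2|b|\sqrt t\,\norm\theta_\infty.\]
If $a(k-n)>0$, we choose $b=a$. Otherwise the hypothesis gives $|a|<|k-n|$, and we choose $b=k-n$. In both cases $\sqrt{b(k-n)}>|a-b|/2$, so we can fix $t$ such that $\kappa>0$.

We finish in the usual way \cite[Chapter VIII]{demailly-book}. Since $\omega'$ is complete, (\ref{eq:gap}) extends to all $k$-forms in the domains of both $D$ and $D^*$. As $D^2=0$, it follows that every $D$-closed $k$-form $\gamma\in L^2$ has a $D$-primitive of norm at most $\kappa^{-1}\norm\gamma_2$. We apply this to $\gamma=e^{-av/2}\alpha$.
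\end{proof}

\subsection{Extrapolation}
\begin{proposition}\label{prop:extrapolation}
If $k$ and $p$ satisfy (\ref{eq:range}), then every $\db$-closed $k$-form $\alpha\in\mathcal L^p$ equals $\db\beta$ for some $\beta\in\mathcal L^p$.
\end{proposition}
\begin{proof}
For $p=2$, this is Proposition \ref{prop:weighted} with $a=0$ and $v=0$. Let $p\neq2$, and put
\[s=\min(p,p'),\qquad\sigma=\frac p{|p-2|}=\frac s{2-s},\qquad a_0=n\Big(1-\frac2p\Big).\]
Then $|a_0|\sigma=n$ and $a_0+k-n=k-2n/p$. So (\ref{eq:range}) says exactly that $(k-n)(a_0+k-n)>0$. We can therefore choose $a$ close to $a_0$, and of the same sign, such that
\[q:=|a|\sigma>n\quad\text{and}\quad(k-n)(a+k-n)>0.\]
We fix $t$ as in Proposition \ref{prop:weighted}.

Given any form $\eta$ with $\norm\eta_{(s)}=1$, apply Theorem \ref{thm:weights} to $g(z)=|\eta|_z^{s/q}$. We call $w=e^{-|a|v}$ the weight of $\eta$. By (\ref{eq:w3}), it satisfies $w(z)\geq|\eta|_z^{2-s}$ and $\sum_zw(z)^\sigma\lesssim1$. By (\ref{eq:w2}), it is comparable to $w(z)$ on $V_z$. These facts and H\"older's inequality give, for any form $\gamma$,
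\begin{equation}\label{eq:holder}
\norm\eta_{L^2(1/w)}\lesssim1,\qquad\norm\gamma_{(s)}\lesssim\norm\gamma_{L^2(1/w)},\qquad\norm\gamma_{L^2(w)}\lesssim\norm\gamma_{(s')}.
\end{equation}
The constants here do not depend on $\eta$.

Suppose that $p<2$, so that $s=p$ and $a<0$. We may assume $\norm\alpha_{(p)}=1$. Let $w$ be the weight of $\alpha$, and note that $e^{-av}=1/w$. By (\ref{eq:holder}) and Proposition \ref{prop:weighted}, we have $\alpha=\db\beta$ with $\beta\in L^2(1/w)\subset\mathcal L^p$.

Suppose now that $p>2$, so that $s=p'$ and $a>0$. We claim that
\begin{equation}\label{eq:dual}
|\langle\alpha,\gamma\rangle|\lesssim\norm\alpha_{(p)}\norm{\db^*\gamma}_{(p')}
\end{equation}
for all smooth compactly supported $k$-forms $\gamma$. The pairing and the adjoint here are the unweighted ones for $\omega$. Write $\db^*\gamma=\norm{\db^*\gamma}_{(p')}\,\eta$ with $\norm\eta_{(p')}=1$, and let $w=e^{-av}$ be the weight of $\eta$. By (\ref{eq:holder}) and Proposition \ref{prop:weighted}, we have $\alpha=\db\beta_w$ with $\norm{\beta_w}_{L^2(w)}\lesssim\norm\alpha_{(p)}$. Hence
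\[|\langle\alpha,\gamma\rangle|=|\langle\beta_w,\db^*\gamma\rangle|\leq\norm{\beta_w}_{L^2(w)}\norm\eta_{L^2(1/w)}\norm{\db^*\gamma}_{(p')},\]
which proves (\ref{eq:dual}). By the Hahn--Banach theorem, there is $\beta\in\mathcal L^p$ with $\langle\beta,\db^*\gamma\rangle=\langle\alpha,\gamma\rangle$ for all $\gamma$. This means that $\db\beta=\alpha$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:vanishing}}
Let $\alpha\in\mathcal S^p$ be a $\db$-closed $k$-form. By Proposition \ref{prop:extrapolation}, $\alpha=\db\beta$ with $\beta\in\mathcal L^p$. By Lemma \ref{lm:heat}, both $e^{-\Delta}\alpha=\db e^{-\Delta}\beta$ and $\alpha-e^{-\Delta}\alpha$ lie in $\db\mathcal S^p$. Thus
\begin{equation}\label{eq:smooth-exact}
\text{every $\db$-closed $k$-form in $\mathcal S^p$ lies in $\db\mathcal S^p$.}
\end{equation}
One more application of Lemma \ref{lm:heat} gives the statement about $\db$ in $L^p$.

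Now let $\alpha\in L^p$ be a $d$-closed $k$-form. By Lemma \ref{lm:heat}, we may assume that $\alpha\in\mathcal S^p$. Suppose that $\alpha$ only has components of bidegree $(l,k-l)$ with $l\geq j$, as is the case for $j=0$. Then the component $\alpha^{j,k-j}$ is $\db$-closed. If $j<k$, then by (\ref{eq:smooth-exact}) it equals $\db\beta$, for some $\beta\in\mathcal S^p$ of bidegree $(j,k-j-1)$. The closed form $\alpha-d\beta\in\mathcal S^p$ only has components with $l\geq j+1$. By induction we reduce to $j=k$. A form of bidegree $(k,0)$ in the image of $\db$ is zero, so then $\alpha=0$ by (\ref{eq:smooth-exact}). This shows that $L^pH^k(X)=0$. \qed

\section{The boundary at infinity}\label{sec:boundary}
Here we prove Theorems \ref{thm:hadamard} and \ref{thm:hyperbolic-groups}. The link with conformal dimension is the following result of Bourdon--Pajot \cite{bp}, which builds on work of Pansu. The non-zero classes come from extending functions that are Lipschitz for an Ahlfors regular metric on the boundary.

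\begin{proposition}\label{prop:bp}
Let $X$ be a pinched Hadamard manifold, or the universal cover of a closed manifold with non-elementary hyperbolic fundamental group. Then $L^pH^1(X)\neq0$ for all $p>\max(1,\Cdim(\partial_\infty X))$.
\end{proposition}

\subsection{Proof of Theorem \ref{thm:hadamard}}
By Shi's estimates for the K\"ahler--Ricci flow (see \cite[\S3]{wy}), $X$ has a K\"ahler metric $\tilde\omega$ that is bi-Lipschitz to $\omega$, and whose curvature tensor is bounded together with all its derivatives. Its unit balls have volume bounded below, so its injectivity radius is positive \cite{cgt}. On a pinched Hadamard manifold, every bounded closed $2$-form has a bounded primitive \cite[0.1.B]{gromov}. So Theorem \ref{thm:vanishing} applies to $\tilde\omega$. Since $n\geq2$ and $L^p$ cohomology is a bi-Lipschitz invariant, we get
\[L^pH^1(X)=0\quad\text{for }1<p<2n.\]
Part (1) now follows from Proposition \ref{prop:bp}.

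By the open mapping theorem, the vanishing has the following consequence for $1<p<2n$. Every Lipschitz function $u$ on $X$ with $du\in L^p$ has a limit $u(\infty)$ at infinity, and
\begin{equation}\label{eq:sobolev}
\norm{u-u(\infty)}_p\lesssim\norm{du}_p.
\end{equation}
We apply this to visual maps. Let $Y$ be a Hadamard manifold with curvature at most $-1$, and let $o\in Y$. Define $\Psi_o:Y\cup\partial_\infty Y\to T_oY$ by
\[\Psi_o(\exp_o(\rho\nu))=\tanh(\rho/2)\,\nu\quad\text{for }|\nu|=1\text{ and }0\leq\rho\leq\infty.\]
Comparison with hyperbolic space gives $|d\Psi_o|\lesssim e^{-\dist(o,\cdot)}$.

For (3), take $Y=X$. If the volume growth rate were less than $2n$, then $d\Psi_o$ would lie in $L^p$ for some $1<p<2n$. This is impossible, because $\Psi_o$ has no limit at infinity.

For (2), take $Y=\mathbb H^{2n}$ and $2n-1<p<2n$. Suppose that $f:X\to Y$ is a coarse embedding. After moving $f$ a bounded distance, we may assume that it is Lipschitz \cite[\S2]{bh}. The map $f$ is proper, and preimages of unit balls have uniformly bounded volume. Hence
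\[\int_X|d(\Psi_o\circ f)|^p\leq C_f\int_Ye^{-p\,\dist(o,\cdot)},\]
where the right-hand side is finite and independent of $o$. In particular $\Psi_o\circ f$ has a limit at infinity. Since $f$ is proper, this means that $f(x)$ converges to a single point $\xi\in\partial_\infty Y$ as $x\to\infty$. By (\ref{eq:sobolev}),
\[\sup_{o\in Y}\int_X|\Psi_o\circ f-\Psi_o(\xi)|^p<\infty.\]
Let $o$ tend to $\xi$ along a geodesic ray. For each fixed $x$, the distance from $o$ to $f(x)$ tends to infinity, and the angle at $o$ between $f(x)$ and $\xi$ tends to $\pi$. So the integrand tends to $2^p$ pointwise. By Fatou's lemma $X$ has finite volume, which is a contradiction. \qed

\subsection{Proof of Theorem \ref{thm:hyperbolic-groups}}
Let $X$ be the universal cover of a closed K\"ahler manifold $M$ with fundamental group $\Gamma$. If $\Cdim(\partial_\infty\Gamma)<4$, then $L^4H^1(X)\neq0$ by Proposition \ref{prop:bp}. A non-elementary hyperbolic group is non-amenable, so $\Gamma$ is of surface type by Theorem \ref{thm:groups}.

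If $M$ is aspherical, then $X$ is K\"ahler hyperbolic, because $\Gamma$ is hyperbolic \cite[0.3.A]{gromov}. For $n\geq2$, Theorem \ref{thm:vanishing} gives $L^pH^1(X)=0$ for all $1<p<2n$. Hence $\Cdim(\partial_\infty\Gamma)\geq2n$ by Proposition \ref{prop:bp}. \qed

\end{document}
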